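\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{The sharp exponent for similar triangles in $\F_p^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the sharp exponent in the Erd\H os--Falconer problem for similarity classes of triangles over prime fields, in every dimension and for every non-degenerate quadratic form. In an anisotropic plane, a set much larger than $p\sqrt{\log p}$ contains triangles of almost every shape. This lowers the exponent $\frac43$ of Bennett, Hart, Iosevich, Pakianathan and Rudnev to the optimal value $1$. In $\F_p^d$ the exponent is $\frac d2$ for elliptic forms and $\frac{d+1}2$ for all others. In anisotropic planes we also find the least number of shapes of $(k+1)$-tuples determined by a non-collinear set of any given size, up to a logarithm for $k=2$ and up to a constant for $k\geq3$. The main tool is a Szemer\'edi--Trotter theorem in characteristic $p$ which remains valid past the scale at which subplanes over $\F_p$ appear, and which shows that a few such subplanes account for all excess lines.
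\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Erd\H os--Falconer problems ask how many points in a vector space over a finite field force a positive proportion of all configurations of a given kind. Bennett, Hart, Iosevich, Pakianathan and Rudnev \cite{BHIPR} posed this question for simplices up to congruence and up to similarity. They reduced both versions to moments of the function $g\mapsto|E\cap g^{-1}E|$ on a group of transformations.

There has been great progress on distances and congruence classes. The distance problem was studied in \cite{IR07,CEHIK12,MPPRS}, and Pham, Shen, Tran and Xue \cite{PSTX} recently obtained the conjectured exponent $\frac d2$ in even dimensions over prime fields. For congruence classes see \cite{PSX1,PSX2,PHSTX}. For similar triangles in the plane, the best exponent we know of is still the $\frac43$ of \cite{BHIPR}. Over the reals, the corresponding results go back to Elekes \cite{El97} and Solymosi and Tardos \cite{ST07}, and rest on the Szemer\'edi--Trotter theorem in $\mathbb C^2$.

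\begin{definition}
Let $p$ be an odd prime and $Q$ a non-degenerate quadratic form on $\F_p^d$. The \emph{similarity class} of $(x_0,\dots,x_k)$ is the vector $(Q(x_i-x_j))_{i<j}$, assumed non-zero, taken up to a non-zero scalar. We write $S^d_{k,Q}(E)$ for the set of classes of tuples in $E^{k+1}$. For even $d$, the form is \emph{split} if it vanishes on a subspace of dimension $\frac d2$, and \emph{elliptic} otherwise. An elliptic form in the plane is called \emph{anisotropic}.
\end{definition}

\begin{remark}
The form $x_1^2+\dots+x_d^2$ is elliptic exactly when $d\equiv2$ and $p\equiv3 \bmod 4$. One may instead define similarity by the maps $x\mapsto c\,\theta x+z$ with $\theta\in O(Q)$. Each class of non-degenerate simplices then splits into at most two, which affects only the constants in lower bounds.
\end{remark}

An anisotropic plane is the field $\F_{p^2}$, with $Q$ a multiple of the norm $z\bar z$. The \emph{shape} of a triangle $(a,b,c)$ is $\tau=(c-a)/(b-a)$. The triangle is non-degenerate when $\tau\notin\F_p$, and its similarity class corresponds to the pair $\{\tau,\bar\tau\}$. Two triangles of the same shape give a collinear triple in $E\times E\subset\F_{p^2}^2$.

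This explains the difficulty. Lewko \cite{Lewko} (see also Miao and Xie \cite{MX} for prime fields) proved that $m$ points and $n$ lines in characteristic $p$ have
\begin{equation}\label{lewko}
O\big((mn)^{2/3}+m+n+mn/p\big)
\end{equation}
incidences. The last term contains the characteristic rather than the order of the field. Consequently \eqref{lewko} produces only about $p$ of the $p^2$ shapes. It has to stop there, since the line $E=\F_p$ has no more.

Throughout, $X\ll Y$ and $X=O(Y)$ mean $X\le CY$, where $C$ may depend on $d$ and $k$ only.

\subsection{Statement of main results}

Our main result says that shapes become equidistributed as soon as $E$ is slightly larger than a line.

\begin{theorem}\label{main}
Let $Q$ be anisotropic and $E\subset\F_p^2\cong\F_{p^2}$, with $|E|\geq p$. Let $\mu(\tau)$ be the number of triangles in $E^3$ of shape $\tau$. Then
\begin{equation}\label{variance}
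\sum_{\tau\in\F_{p^2}\setminus\F_p}\Big(\mu(\tau)-\frac{|E|^3}{p^2}\Big)^2\ll |E|^4\log p+\frac{|E|^6}{p^3}.
\end{equation}
Hence $E$ determines all but $O(p+p^4|E|^{-2}\log p)$ of the $\frac12(p^2-p)$ similarity classes of non-degenerate triangles. In particular, it determines almost all of them when $|E|/(p\sqrt{\log p})\to\infty$.
\end{theorem}

The next theorem covers sets of every size and configurations with any number of points.

\begin{theorem}\label{allsizes}
Let $Q$ be anisotropic and let $E\subset\F_p^2$ not be contained in a line. Then
$$|S^2_{2,Q}(E)|\gg\min\Big\{p^2,\frac{|E|^2}{\log|E|}\Big\},\qquad
|S^2_{k,Q}(E)|\gg\min\{p^{2k-2},|E|^k\}\quad(k\geq3).$$
\end{theorem}

The same proof gives a sum-product estimate. By an \emph{$\F_p$-line} in a field of characteristic $p$ we mean a set $u+v\F_p$ with $v\neq0$.

\begin{corollary}\label{spcor}
Let $A$ be a finite subset of a field of odd characteristic $p$, not contained in an $\F_p$-line. Then
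$$\Big|\Big\{\frac{c-a}{b-a}:a,b,c\in A,\ a\ne b\Big\}\Big|\gg\min\Big\{p^2,\frac{|A|^2}{\log|A|}\Big\}.$$
\end{corollary}

In higher dimensions the answer depends on the type of the form.

\begin{theorem}\label{higher}
Let $d\geq2$. Put $\sigma=\frac d2$ if $d$ is even and $Q$ is elliptic, and $\sigma=\frac{d+1}2$ otherwise. There are $C,c>0$, depending only on $d$, such that for $E\subset\F_p^d$,
$$\mbox{if }\ |E|\geq Cp^\sigma\sqrt{\log p}\ \mbox{ then }\ |S^d_{2,Q}(E)|\geq cp^2.$$
\end{theorem}

These results rest on an incidence theorem. Let $\K$ be an algebraically closed field of odd characteristic $p$. For $M\in GL_3(\K)$ put
$$\Pi_M=\{(x,y)\in\K^2:\ (x,y,1)^T\mbox{ is a scalar multiple of }M(x^p,y^p,1)^T\}.$$
We call this set a \emph{subplane}. The identity matrix gives $\F_p^2$.

\begin{theorem}\label{incidence}
There is an absolute constant $C_0\geq100$ with the following property. Let $\cP\subset\K^2$ have $m$ points, and let $r$ be an integer with
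$$C_0\max\{1,m/p^2\}\le r\le\sqrt m.$$
Then there is a family of at most $5m/r^2$ subplanes such that all but $O(m^2/r^3)$ of the non-vertical lines with at least $r$ points of $\cP$ contain at least $r/2$ points of $\cP\cap\Pi$, for some $\Pi$ in the family.
\end{theorem}

By comparison, \eqref{lewko} requires $r\geq Cm/p$. Our proof starts from Lewko's idea of interpolating with an extra slope variable, in the radial form used in \cite{PSTX}; see also \cite{QH}. The new step is the analysis of the factors which are constant along lines to first order. Such a factor relates a line to the Frobenius image of a point. A second use of B\'ezout's theorem forces this relation to be bilinear whenever it carries many lines. Playing Hessians against Frobenius is in the spirit of St\"ohr and Voloch \cite{SV86}.

\subsection{Sharpness of results}

\begin{theorem}\label{sharpness}
Let $Q$ be a non-degenerate form on $\F_p^d$, $d\geq2$.

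i) If $Q$ is elliptic, some set of size $p^{d/2}$ determines $O(p)$ similarity classes of triangles.

ii) If $d$ is odd, some set of size $p^{(d+1)/2}$ determines $O(p)$ such classes.

iii) If $Q$ is split and $1\le L\le p$, some set of size $Lp^{d/2}$ determines $O(L^2p)$ such classes.

iv) If $d=2$ and $2\le L\le p$, some non-collinear set $E$ of size $L^2$ has $|S^2_{k,Q}(E)|\le(4|E|)^k$ for all $k$.
\end{theorem}

Thus every exponent above is best possible. In an anisotropic plane the threshold for $(k+1)$-tuples, $k\geq3$, has order exactly $p^{2-2/k}$.

\begin{remark}
Theorem 1.9 in the November 2013 version of \cite{BHIPR} states the exponent $\frac43$ for the standard form and all odd $q$. Part iii) shows that primes $q\equiv1\bmod4$ must be excluded. The correct exponent for them is $\frac32$.
\end{remark}

\begin{remark}
We do not know whether the logarithms are needed for triangles. The results on similarity classes are for prime fields only. The proof uses polynomials of degree less than $p^2$, so that only one power of Frobenius can occur.
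\end{remark}

\section{Proof of Theorem \ref{incidence}}

We write $\ell=(t_0,w_0)$ for the line $y=t_0x+w_0$. A polynomial $G\in\K[x,y,t]$ has \emph{bidegree} $(a,s)$ if it has total degree $a$ in $(x,y)$ and degree $s$ in $t$. It \emph{vanishes on $\ell$} if $G(x,t_0x+w_0,t_0)\equiv0$.

\begin{lemma}\label{bezout}
Coprime polynomials of bidegrees at most $(a,s)$ and $(a',s')$ vanish together on at most $as'+a's$ lines.
\end{lemma}

\begin{proof}
If neither polynomial involves $t$, there is no common line. Otherwise their resultant in $t$ is a non-zero polynomial in $(x,y)$ of degree at most $as'+a's$. It lies in the ideal they generate, so it is divisible by the equation of every common line.
\end{proof}

Put $w=y-tx$, so that $\K[x,y,t]=\K[x,t,w]$. Let $X^{(j)}G$ be the coefficient of $u^j$ in $G(x+u,y+tu,t)$. In the coordinates $(x,t,w)$ this is the $j$-th Hasse derivative in $x$. In particular $X=X^{(1)}$ equals $\partial_x+t\partial_y$ in the original coordinates.

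If $G$ has bidegree $(a,s)$ and $j\geq1$, then $X^{(j)}G$ has bidegree at most $(a-1,s+j)$ and vanishes on every line on which $G$ does. By Lemma \ref{bezout},
\begin{equation}\label{hasse}
\mbox{an irreducible $G$ with $X^{(j)}G\neq0$ vanishes on at most $a(2s+j)$ lines.}
\end{equation}

\subsection{Polynomials killed by $X$}

For $H\in\K[\xi,\eta,t,w]$ define
$$H^*(x,y,t)=H(x^p,y^p,t,y-tx).$$
The map $H\mapsto H^*$ has image $\K[x^p,t,w]=\ker X$. Its kernel is generated by
$$\Phi=\eta-t^p\xi-w^p.$$
The bidegree of $H$ is the pair of its total degrees in $(\xi,\eta)$ and in $(t,w)$. Note that $H^*$ vanishes on $\ell=(t_0,w_0)$ if and only if $H(\cdot,\cdot,t_0,w_0)$ vanishes on the line $\ell^{(p)}=(t_0^p,w_0^p)$.

\begin{lemma}\label{structure}
Let $G$ be irreducible of bidegree $(a,s)$, with $s<p$ and $XG=0$. Then $s\geq1$, and $G=F^*$ for an irreducible $F$ of bidegree $(\delta,s)$ with $\delta\le a/p$.
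\end{lemma}

\begin{proof}
Write $G=\sum x^{pi}y^{pj}G_{ij}$, where each $G_{ij}$ has degree less than $p$ in $x$ and in $y$. The operator $X$ respects this decomposition, so $XG_{ij}=0$.

Let $g=\sum_{l\le s}t^lg_l(x,y)$ be one of the $G_{ij}$. We claim that $g$ is a polynomial of total degree at most $s$ in $(t,w)$. The equation $Xg=0$ says
$$\partial_xg_0=0,\qquad\partial_xg_l=-\partial_yg_{l-1},\qquad\partial_yg_s=0.$$
Hence $g_0$ depends only on $y$, and $\partial_y^{s+1}g_0=\pm\partial_x^s\partial_yg_s=0$. As $\deg g_0<p$, this gives $\deg g_0\le s$. Now $(g-g_0(w))/t$ satisfies the same hypotheses with $s-1$ in place of $s$. The claim follows by induction.

So $G=F^*$ with $F$ of bidegree at most $(a/p,s)$. The degree of $F$ in $(t,w)$ is exactly $s$, because $G$ has degree $s$ in $t$. If $s=0$ then $G$ is a $p$-th power, which is impossible. Finally, $\ker(H\mapsto H^*)$ contains no non-zero element of degree less than $p$ in $(t,w)$. So a non-constant factor of $F$ has non-constant image, and $F$ is irreducible.
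\end{proof}

The next lemma is the key to the proof. It upgrades divisibility on the Frobenius graph to divisibility in all four variables.

\begin{lemma}\label{frobenius}
In Lemma \ref{structure}, suppose that $s<p/3$ and $\delta\geq1$. Let $H$ have bidegree at most $(3\delta,3s)$ and not be divisible by $F$. Then $G$ and $H^*$ vanish together on at most $9as$ lines.
\end{lemma}

\begin{proof}
Since $s<p\le p\delta\le a$, the bidegree of $H^*$ is at most $(6a,3s)$. By Lemma \ref{bezout} it suffices to show that $G$ does not divide $H^*$.

Suppose it does. The quotient is killed by $X$, so $H\in(F,\Phi)$. Work over the field $\K'=\K(x,y)$, with $\xi=x^p$ and $\eta=y^p$. By Gauss's lemma $F$ and $H$ are coprime in $\K(\xi,\eta)[t,w]$, and hence in $\K'[t,w]$. B\'ezout's theorem gives
$$\dim_{\K'}\K'[t,w]/(F,\Phi)\le\dim_{\K'}\K'[t,w]/(F,H)\le3s^2.$$
On the other hand $\Phi=(y-tx-w)^p$, and the restriction of $F$ to the line $w=y-tx$ is $G$, which has degree $s$ in $t$. So the left side equals $ps$. This contradicts $s<p/3$.
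\end{proof}

\subsection{Bilinear relations}

We need a formal version of the fundamental theorem of projective geometry.

\begin{lemma}\label{collineation}
Let $\varphi\in\K[[T,W]]^2$ have invertible differential at the origin, and let $\theta_0\in\K$. Suppose that the three points $\varphi(T_j,\Omega-\theta T_j)$, $j=0,1,2$, are collinear, in the sense that the usual $3\times3$ determinant vanishes in $\K[[T_0,T_1,T_2,\Omega,\theta-\theta_0]]$. Then $\varphi=(L_1/L_0,L_2/L_0)$ for linearly independent polynomials $L_0,L_1,L_2$ of degree at most one.
\end{lemma}

\begin{proof}
The hypothesis is preserved when $\varphi$ is followed by a projective transformation regular at $\varphi(0)$. So we may assume $\varphi=(T,W)+(V_1,V_2)+\cdots$, where $V_1,V_2$ are homogeneous of degree $n\geq2$ and the dots are terms of higher degree.

Each part of the determinant which is homogeneous in $(T_0,T_1,T_2,\Omega)$ is a polynomial in $\theta$, and vanishes. Put
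$$g(T)=(V_2+\theta V_1)(T,\Omega-\theta T).$$
Adding $\theta$ times the first coordinate to the second, we see that the part of degree $n+1$ is $\det(1,T_j,g(T_j))_{j=0,1,2}$. Hence $g$ has degree at most one in $T$.

The coefficient of $T^n$ in $g$ gives $TV_2=WV_1$. Thus $(V_1,V_2)=f\cdot(T,W)$ with $f$ homogeneous of degree $n-1$, and $g=\Omega f(T,\Omega-\theta T)$. The coefficient of $T^{n-1}$ now shows that $f=0$ or $n=2$. When $n=2$, we remove the quadratic terms by composing with $z\mapsto z/(1+f(z))$. After this no non-linear term can remain.
\end{proof}

For $F\in\K[\xi,\eta,t,w]$ put
$$H_1=F_\eta^2F_{\xi\xi}-2F_\xi F_\eta F_{\xi\eta}+F_\xi^2F_{\eta\eta},\qquad
H_2=F_w^2F_{tt}-2F_tF_wF_{tw}+F_t^2F_{ww}.$$
For fixed $(t,w)$, the polynomial $H_1$ vanishes on every line of the $(\xi,\eta)$-plane on which $F$ vanishes. The same holds for $H_2$ with the two planes exchanged. For $P=(x,y)$ write $P^p=(x^p,y^p)$.

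\begin{lemma}\label{bilinear}
Let $F$ be irreducible of bidegree $(\delta,s)$ with $\delta,s<p$, and suppose that $F$ divides $H_1$ and $H_2$. Suppose that $F^*$ vanishes on a line $\ell$ which contains two distinct points $P_j=(x_j,y_j)$, $j=1,2$, with
\begin{equation}\label{flag}
F_\eta F_w\neq0\quad\mbox{and}\quad F_t=x_jF_w\quad\mbox{at }(P_j^p,\ell).
\end{equation}
Then $F=\eta L_0-\xi L_1-L_2$, where $L_0,L_1,L_2\in\K[t,w]$ are linearly independent and of degree at most one.
\end{lemma}

\begin{proof}
Write $\ell=(t_0,w_0)$, $T=t-t_0$ and $W=w-w_0$. Consider the formal germ $Z$ of $\{F=0\}$ at $z=(P_1^p,\ell)$. It is the graph of a power series $\eta=\psi(\xi,t,w)$, and $\psi_{\xi\xi}=-H_1/F_\eta^3=0$ on $Z$. Therefore
$$\psi\equiv\xi\varphi_1+\varphi_2\pmod{(\xi-x_1^p)^p},\qquad\varphi_1,\varphi_2\in\K[[T,W]].$$
Then $F(\xi,\xi\varphi_1+\varphi_2,t,w)$ is a polynomial in $\xi$ of degree less than $p$ which is divisible by $(\xi-x_1^p)^p$. Hence
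\begin{equation}\label{identity}
F(\xi,\xi\varphi_1+\varphi_2,t,w)=0,
\end{equation}
and $\psi=\xi\varphi_1+\varphi_2$. At $T=W=0$ this line must be $\ell^{(p)}$.

Differentiate \eqref{identity} in $t$ and $w$, and evaluate at $\xi=x_j^p$, $T=W=0$. By \eqref{flag}, the vector $x_j^p\nabla\varphi_1+\nabla\varphi_2$ is a non-zero multiple of $(x_j,1)$. Since $x_1\neq x_2$, the map $\varphi=(\varphi_1,\varphi_2)$ has invertible differential.

The same argument with $H_2$ shows that $Z$ is also given by
$$W=\Omega(\xi,\eta)-\theta(\xi,\eta)T,$$
where $\Omega,\theta$ are power series at $P_1^p$ and $\Omega(P_1^p)=0$. Thus
\begin{equation}\label{linetoline}
\eta=\xi\varphi_1(T,\Omega-\theta T)+\varphi_2(T,\Omega-\theta T).
\end{equation}
Differentiating in $T$ gives $\theta=\psi_t/\psi_w$ on $Z$. In the coordinates $(\xi,T,W)$ this is a fractional linear function of $\xi$, with non-zero derivative because $\varphi$ has invertible differential. So $(\theta,T,W)$, and hence $(\theta,\Omega,T)$, are formal coordinates on $Z$. As $(\xi,\eta,T)$ are coordinates too, $\xi$ and $\eta$ are power series in $\theta-\theta(P_1^p)$ and $\Omega$.

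Now \eqref{linetoline} gives the hypothesis of Lemma \ref{collineation}, so $\varphi=(L_1/L_0,L_2/L_0)$. By \eqref{identity} and Gauss's lemma, the irreducible polynomial $\eta L_0-\xi L_1-L_2$ divides $F$. Rescaling the $L_i$ finishes the proof.
\end{proof}

\subsection{Counting rich lines}

Let $\cL$ be the set of non-vertical lines with at least $r$ points of $\cP$. Put
$$s=\lceil4m/r^2\rceil\le5m/r^2,\qquad a=rs-1<5m/r<p^2.$$
Then $as\ll m^2/r^3$.

Polynomials of bidegree at most $(a,s)$ form a space of dimension greater than $r^2s^3/2\geq2ms^2$. For a point $(x_0,y_0)$, the condition
$$G(x_0+u,y_0+tu,t)\equiv0\pmod{u^s}\quad\mbox{in }\K[u,t]$$
consists of at most $2s^2$ linear equations. So some $G\neq0$ satisfies it at every point of $\cP$. On a line of $\cL$, this $G$ has at least $rs>a$ zeros counted with multiplicity. Hence it vanishes on the line.

Let $G_i$ be the distinct irreducible factors of $G$, with bidegrees $(a_i,s_i)$. Then $\sum a_i\le a$ and $\sum s_i\le s$. Let $\cL_i\subset\cL$ consist of the lines on which $G_i$ vanishes, so that $\cL=\bigcup\cL_i$. We show that for each $i$, either
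\begin{equation}\label{target}
|\cL_i|\ll a_is+ms_i/r,
\end{equation}
or $s_i=1$ and all but $2m/r$ lines of $\cL_i$ contain $r/2$ points of $\cP$ in a single subplane. Summing over $i$ then proves the theorem.

A point $P$ lying on more than $s_i$ lines of $\cL_i$ satisfies $G_i(P,t)\equiv0$, since the slopes of these lines are roots. We call such a point of $\cP$ \emph{good}. The other points contribute at most $ms_i$ incidences with $\cL_i$.

\medskip
\emph{Case 1: $G_i\in\K[t,w]$.} If $(x_0,y_0)$ is good, then $G_i$ is a constant multiple of $w+x_0t-y_0$. So there is at most one good point, and $(r-1)|\cL_i|\le ms_i$. This gives \eqref{target}.

\medskip
\emph{Case 2: $G_i\notin\K[t,w]$, and either $XG_i\neq0$ or $s\geq p/100$.} If $XG_i\neq0$, apply \eqref{hasse} with $j=1$. Otherwise $G_i$ is a non-constant polynomial in $x^p$ over $\K[t,w]$, of degree less than $p$ in $x^p$ because $a<p^2$. So $X^{(p)}G_i\neq0$, and we apply \eqref{hasse} with $j=p\le100s$. Either way \eqref{target} holds.

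\medskip
\emph{Case 3: $G_i\notin\K[t,w]$, $XG_i=0$ and $s<p/100$.} By Lemma \ref{structure}, $G_i=F^*$ with $F$ of bidegree $(\delta,s_i)$, where
$$1\le\delta\le a/p<\min\{p,r/100\}.$$
Call a line of $\cL_i$ \emph{good} if it has at least $r/2$ good points. At most $2ms_i/r$ lines of $\cL_i$ are not good. So \eqref{target} holds unless there are more than $18a_is_i$ good lines, which we now assume.

Let $\ell=(t_0,w_0)$ be a good line. Since $F(\cdot,\ell)$ vanishes on $\ell^{(p)}$, we have
\begin{equation}\label{alongline}
H_1=0\quad\mbox{and}\quad F_\xi=-t_0^pF_\eta\qquad\mbox{on }\ell^{(p)}\times\{\ell\}.
\end{equation}
If $P=(x,y)\in\ell$ is good, then $F(P^p,\cdot)$ vanishes on the line $w=y-tx$. Hence
\begin{equation}\label{alongpencil}
H_2=0\quad\mbox{and}\quad F_t=xF_w\qquad\mbox{at }(P^p,\ell).
\end{equation}
The restriction of $H_2$ to $\ell^{(p)}\times\{\ell\}$ has degree at most $3\delta<r/2$, so it is zero. Thus $H_1^*$ and $H_2^*$ vanish on every good line. By Lemma \ref{frobenius}, $F$ divides $H_1$ and $H_2$.

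If $F_\eta^*$ vanishes on a good line, so does $F_\xi^*$, by \eqref{alongline}. If $F_w^*$ vanishes on a good line, so does $F_t^*$, by \eqref{alongpencil} and the same degree count. Since $1\le\delta,s_i<p$, one of $F_\xi,F_\eta$ and one of $F_t,F_w$ is non-zero, and therefore not divisible by $F$. By Lemma \ref{frobenius}, $F_\eta^*F_w^*$ vanishes on at most $18a_is_i$ good lines.

Choose a good line $\ell$ on which it does not vanish. Then $F_\eta F_w$ has at most $2\delta$ zeros on $\ell^{(p)}\times\{\ell\}$, so at least two good points of $\ell$ satisfy \eqref{flag}. Lemma \ref{bilinear} gives $F=\eta L_0-\xi L_1-L_2$. In particular $s_i=1$.

For a good point $(x,y)$, the non-zero polynomial $y^pL_0-x^pL_1-L_2$ vanishes on $w=y-tx$. It is therefore proportional to $w+xt-y$. Since the $L_j$ are independent, this says that $(x,y)\in\Pi_M$ for an invertible matrix $M$ depending only on $F$. Every good line thus has $r/2$ points in $\cP\cap\Pi_M$. This completes the proof of Theorem \ref{incidence}. \qed

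\section{Proof of the main result}

Let $A\subset\K$ have $N\geq2$ elements. Let $\mathcal G$ be the group of maps $g(z)=\alpha z+\beta$ with $\alpha\in\K^*$, $\beta\in\K$. Put
$$A_g=A\cap g^{-1}A,\qquad n(g)=|A_g|.$$
A triple is \emph{non-collinear} if no $\F_p$-line contains it. Let $\nu(g)$ be the number of ordered non-collinear triples in $A_g$. Finally, put $r_0=\lceil C_0\max\{1,N^2/p^2\}\rceil$.

\begin{proposition}\label{heavy}
For every integer $r\geq r_0$,
$$\sum_{g:\ r\le n(g)<2r}\nu(g)\ll N^4.$$
\end{proposition}

\begin{proof}
We may assume $r\le N$. The graph of $g$ is a line with $n(g)$ points of $\cP=A\times A$. Apply Theorem \ref{incidence} with $m=N^2$. The $O(N^4/r^3)$ lines outside the subplanes contribute $O(N^4)$. There are $O(N^2/r^2)$ subplanes, so it suffices to show that each $\Pi_M$ contributes $O(r^2N^2)$.

Write $M=(m_{ij})$. The points of $\Pi_M$ satisfy
\begin{equation}\label{subplane}
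x(m_{31}x^p+m_{32}y^p+m_{33})=m_{11}x^p+m_{12}y^p+m_{13}.
\end{equation}
Suppose $(m_{12},m_{32})\neq(0,0)$. Then \eqref{subplane} determines $y$ from $x$ for all but at most one $x$, so $|\cP\cap\Pi_M|\le2N$. Counting pairs of points, only $O(N^2/r^2)$ lines contain $r/2$ points of this set. They contribute $O(rN^2)$. The case $(m_{21},m_{31})\neq(0,0)$ is symmetric.

In the remaining case, \eqref{subplane} reads $x=cx^p+c'$ with $c\neq0$. Its solutions form an $\F_p$-line $\Gamma$. Likewise $y$ lies on an $\F_p$-line $\Gamma'$. Any $g$ whose graph has two points in $\Pi_M$ then maps $\Gamma$ onto $\Gamma'$.

Such a map is determined by its value at any one point outside $\Gamma$. Indeed, after normalizing $\Gamma=\Gamma'=\F_p$ we have $\alpha,\beta\in\F_p$, and $1,z$ are independent over $\F_p$ when $z\notin\F_p$. Therefore
$$\sum_{g:\ g\Gamma=\Gamma'}|A_g\setminus\Gamma|\le N^2.$$
A non-collinear triple has a point outside $\Gamma$, so $\nu(g)\le3(2r)^2|A_g\setminus\Gamma|$. The contribution is again $O(r^2N^2)$.
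\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take $A=E\subset\F_{p^2}$. Every $g$ with $n(g)\geq2$ has coefficients in $\F_{p^2}$. In this subsection we sum only over the $p^2(p^2-1)$ maps with such coefficients. Two non-collinear triples have the same shape exactly when a map $g$, necessarily unique, takes one to the other. Thus
$$\sum_{\tau\notin\F_p}\mu(\tau)^2=\sum_g\nu(g).$$

Put $\lambda=N^2/p^2\geq1$. Since $\sum_gn(g)=(p^2-1)N^2$ and $\sum_gn(g)(n(g)-1)=N^2(N-1)^2$, we have
$$\sum_g(n(g)-\lambda)=0,\qquad\sum_g(n(g)-\lambda)^2=p^2N^2\Big(1-\frac N{p^2}\Big)^2\le p^2N^2.$$
For $0\le n<r_0$,
$$n^3=\lambda^3+3\lambda^2(n-\lambda)+(n+2\lambda)(n-\lambda)^2\le\lambda^3+3\lambda^2(n-\lambda)+(r_0+2\lambda)(n-\lambda)^2.$$
The right side is positive for $n\geq r_0$ as well. Summing it over all $g$, and using $r_0\ll\lambda$, gives
$$\sum_{g:\ n(g)<r_0}\nu(g)\le\frac{N^6}{p^2}+O(N^4).$$
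Applying Proposition \ref{heavy} on each dyadic range above $r_0$, we obtain
\begin{equation}\label{second}
\sum_{\tau\notin\F_p}\mu(\tau)^2\le\frac{N^6}{p^2}+O(N^4\log p).
\end{equation}

Next, as $\Gamma$ runs over the lines of $\F_p^2$, counting pairs gives $\sum_\Gamma(|E\cap\Gamma|-N/p)^2\le pN$. Since $|E\cap\Gamma|\le p$, it follows that $\sum_\Gamma|E\cap\Gamma|^3\ll N^3/p+p^2N$. Hence
\begin{equation}\label{first}
\sum_{\tau\notin\F_p}\mu(\tau)=N^3-O(N^3/p+p^2N).
\end{equation}
Expanding the square and inserting \eqref{second} and \eqref{first} proves \eqref{variance}. Each missing shape contributes $N^6/p^4$ to the left side of \eqref{variance}, which gives the remaining assertions. \qed

\subsection{Proof of Theorem \ref{allsizes} and Corollary \ref{spcor}}

Let $A\subset\K$ not lie in an $\F_p$-line, and let $k\geq2$. Consider the tuples $(x_0,\dots,x_k)\in A^{k+1}$ whose first three entries are non-collinear. The \emph{shape} of such a tuple is the vector with entries $(x_j-x_0)/(x_1-x_0)$, $2\le j\le k$. Shapes correspond to $\mathcal G$-orbits.

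Suppose first that an $\F_p$-line $\Gamma$ contains more than $N/2$ points of $A$. Fix $x_2\in A\setminus\Gamma$, take distinct $x_0,x_1\in A\cap\Gamma$, and take the other entries arbitrarily. Only the identity preserves $\Gamma$ and fixes $x_2$. So these $\gg N^k$ tuples have distinct shapes.

Otherwise there are $\gg N^{k+1}$ tuples. The number of pairs of tuples with equal shape is $\sum_g\nu(g)n(g)^{k-2}$. The maps with $n(g)<r_0$ contribute at most
$$r_0^{k-1}\sum_gn(g)(n(g)-1)\ll N^4+\frac{N^{2k+2}}{p^{2k-2}}.$$
By Proposition \ref{heavy}, the other maps contribute $O(N^4\log N)$ if $k=2$, and $O(N^{k+2})$ if $k\geq3$. By Cauchy--Schwarz, the number of shapes is
$$\gg\min\{p^2,N^2/\log N\}\quad(k=2),\qquad\gg\min\{p^{2k-2},N^k\}\quad(k\geq3).$$
This proves Corollary \ref{spcor}.

For Theorem \ref{allsizes} it remains to check that a similarity class contains at most two shapes. Normalize $x_0=0$ and $x_1=1$. The norms of $x_j$ and $x_j-1$ determine $x_j$ up to conjugation. Once $x_2\notin\F_p$ is chosen, the norm of $x_j-x_2$ removes this ambiguity. \qed

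\section{Proof of Theorem \ref{higher}}

By enlarging $C$ we may assume that $p$ is large. Write $N=|E|$. Anisotropic planes are covered by Theorem \ref{allsizes}.

\subsection{The split plane}

Let $Q=x_1x_2$ and $N\geq Cp^{3/2}\sqrt{\log p}$. At least $N^3/2$ triples in $E^3$ have three distinct first coordinates and three distinct second coordinates. Such a triple has a shape $\tau_i\in\F_p$ in each coordinate. Its distances are proportional to $(1,\tau_1\tau_2,(1-\tau_1)(1-\tau_2))$, so its class determines $\{\tau_1,\tau_2\}$.

Let $g=(g_1,g_2)$ run over pairs of invertible affine maps of $\F_p$, and put $n(g)=|E\cap g^{-1}E|$. By Cauchy--Schwarz it suffices to prove
\begin{equation}\label{splitgoal}
\sum_gn(g)^3\ll N^6/p^2.
\end{equation}

Let $f_i(x)$ be the number of points of $E$ with $i$-th coordinate $x$. Let $f_0$ be the orthogonal projection of $1_E$ onto the characters with both frequencies non-zero. By orthogonality,
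$$n(g)=u_1(g_1)+u_2(g_2)-\frac{N^2}{p^2}+n_0(g),$$
where $u_i(g_i)=\frac1p\sum_xf_i(x)f_i(g_ix)$ and $n_0(g)=\sum_zf_0(z)f_0(gz)$.

The linear parts of the maps $g$ act simply transitively on these frequencies. Plancherel's theorem therefore gives $\sum_gn_0(g)^2=p^2\|f_0\|_2^4\le p^2N^2$. Also $|n_0|\le N$, so $\sum_g|n_0(g)|^3\le p^2N^3$.

Now let $I,J\subset\F_p$ and $m=|I||J|$. By \eqref{lewko}, for $r\geq C'(1+m/p)$ with $C'$ a large constant, there are $O(m^2/r^3)$ affine maps $h$ with $|I\cap h^{-1}J|\geq r$. Here we used that $r\le\sqrt m$ if any such map exists. Treating smaller $r$ by the first two moments, we get
$$\sum_h|I\cap h^{-1}J|^3\ll m^3/p+m^2\log p+mp.$$
Write $f_i=\sum_{j=1}^p1_{I_j}$ with $I_j=\{f_i\geq j\}$. By H\"older's inequality, $\sum_j|I_j|^\gamma\le p^{1-\gamma}N^\gamma$ for $0<\gamma\le1$. The triangle inequality in $\ell^3$ then yields
$$\sum_hu_i(h)^3\ll\frac{N^6}{p^4}+\frac{N^4\log p}p+p^2N^2.$$
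Altogether $\sum_gn(g)^3\ll N^6/p^2+pN^4\log p+p^4N^2+p^2N^3$, which implies \eqref{splitgoal}.

\subsection{Reduction to the plane}

The following lemma is a version of the extraction argument of Pham, Shen and Xue \cite{PSX1}. We include its short proof.

\begin{lemma}\label{extraction}
Let $d\geq4$, and define $h$ by $d-2h\in\{2,3\}$. There are a totally isotropic subspace $U$ of dimension $h$ and a set $E'\subset U^\perp/U$ such that $|E'|\gg\min\{N/p^h,p^{d-2h}\}$ and every distance vector of a tuple in $E'$ is realized in $E$.
\end{lemma}

\begin{proof}
For $s\neq0$, convolution with $e^{2\pi isQ(z)/p}$ has norm $p^{d/2}$. Hence at most $N^2/p+p^{d/2}N$ pairs in $E^2$ have $Q(x-y)=0$.

Choose $U$ uniformly at random. By Witt's theorem, each of the $\gg p^{d-1}$ non-zero null vectors lies in $U$ with probability $O(p^{h+1-d})$. As $h+1\le d/2$, for some $U$ there are $O(N+N^2p^{h-d})$ pairs with $x-y\in U$. By Cauchy--Schwarz, the image of $E$ in $\F_p^d/U$ has size $\gg\min\{N,p^{d-h}\}$.

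Let $E'$ be the largest intersection of this image with one of the $p^h$ cosets of $U^\perp/U$, translated into $U^\perp/U$. Within a coset of $U^\perp$, the value $Q(x-y)$ depends only on $x$ and $y$ modulo $U$. So $E'$ has the required properties.
\end{proof}

For even $d$, the plane $U^\perp/U$ is anisotropic if $Q$ is elliptic and split if $Q$ is split. In both cases the theorem follows from the planar result.

For odd $d$, the lemma reduces us to a set of size $\gg\min\{Cp^2\sqrt{\log p},p^3\}$ in dimension three. A non-degenerate ternary space contains an anisotropic plane. Some translate of this plane holds at least a $1/p$ proportion of the set, and Theorem \ref{allsizes} applies there. \qed

\section{Proof of Theorem \ref{sharpness}}

For i) and ii), let $U$ be a maximal totally isotropic subspace. Its dimension is $\frac d2-1$ in the first case and $\frac{d-1}2$ in the second. Take $e\in U^\perp$ with $Q(e)\neq0$, and put $E=U+\F_pe$. The distance vector of every triangle in $E$ is proportional to $(a^2,b^2,(a-b)^2)$ for some $a,b\in\F_p$. So there are at most $p+1$ classes.

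For iii), take $U$ totally isotropic of dimension $\frac d2-1$, and choose coordinates on $U^\perp/U$ in which the form is $x_1x_2$. Let $E\subset U^\perp$ be the preimage of $\{1,\dots,L\}\times\F_p$. Then $|E|=Lp^{d/2}$. Every distance vector has the form
$$(au,\ bv,\ (a-b)(u-v)),$$
where $a,b$ are integers with $|a|,|b|<L$, and $u,v\in\F_p$. Its class depends only on $a$, $b$ and $(u:v)$. So there are at most $4L^2(p+1)$ classes.

For iv), take $E=\{1,\dots,L\}^2$. The class of a tuple is determined by the $k$ differences $x_j-x_0$, and $|E-E|\le4|E|$. \qed

\end{document}
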